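\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmannounce}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Fr}{\mathrm{Fr}}

\begin{document}
\title[The Bass--Tate conjecture for surfaces]{The Bass--Tate conjecture for surfaces over finite fields via functional equations}
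\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bass and Tate asked whether the Milnor $K$-groups of a field are torsion beyond its Kronecker dimension. In positive characteristic this was known for finite fields and for function fields of curves. We prove it for function fields of surfaces. We read the Steinberg relation as a functional equation for real-valued functions on the $\overline{\F}_p$-points of a variety, and show by averaging over large finite fields that such equations have only the obvious solutions. We also deduce cases of Parshin's conjecture in all dimensions, with an application to the $K$-theory of Frobenius semi-linear endomorphisms.
\end{abstract}
\maketitle

Let $F$ be a field of transcendence degree $d$ over $\F_p$. The Milnor $K$-group $K^M_n(F)$ has elements of infinite order for every $n\le d$. In 1973 Bass and Tate asked whether it is torsion for every $n>d$ \cite[Question after 5.10]{BT}. The positive answer is known as the Bass--Tate conjecture; see \cite[\S5.2]{Deg} for a recent discussion. It holds for $d=0$ by a computation of Steinberg, and Bass and Tate proved it for $d=1$. We settle the next case.

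\begin{thmannounce}
Let $F$ be a field of transcendence degree at most two over $\F_p$. Then $K^M_3(F)$ is a torsion group, and $K^M_n(F)=0$ for all $n\ge4$.
\end{thmannounce}

See Theorem \ref{thm:main}. It follows that three non-zero elements of any field of characteristic $p$ are algebraically dependent over $\F_p$ if and only if their symbol is torsion.\medskip

If $F$ is the function field of a smooth projective surface $X$ over a finite field, then $K_3^M(F)_\Q$ is the weight three part of $K_3(X)_\Q$. So the theorem is a part of Parshin's conjecture, which predicts $K_m(X)_\Q=0$ for all $m\geq1$. Geisser \cite{Gei} derived such vanishing from the Tate conjecture together with the agreement of rational and numerical equivalence. The established unconditional cases, due to Soul\'e \cite{Sou}, Kahn \cite{Kahn} and Gregory \cite{Gre}, concern varieties whose motives are built from those of curves.\footnote{The preprints \cite{Pre} and \cite{Sun} announce the general vanishing. I have not verified their arguments, and nothing below uses them.} Our proof needs no information about the motive of $X$. Its main tool is a statement about arbitrary real-valued functions.

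\begin{thmannounce}
Let $E/\overline{\F}_p$ be finitely generated and let $L_0,\dots,L_r$ be intermediate fields which are algebraically closed in $E$. Write $\cF(L)$ for the space of real-valued functions defined on the $\overline{\F}_p$-points of some variety with function field $L$, up to shrinking the variety. Then
\[
\cF(L_0)\cap\sum_{j\ge1}\cF(L_j)=\sum_{j\ge1}\cF(L_0\cap L_j).
\]
\end{thmannounce}

See Theorem \ref{thm:fe}. Over $\mathbf C$ the analogue fails because of $\log|ab|=\log|a|+\log|b|$. The idea of proving rational vanishing by a spectral estimate goes back to Garland \cite{Gar}. The estimate we need is close to Tao's algebraic regularity lemma \cite{Tao} and to the asymptotic freedom of Chevalier and Hrushovski \cite{CH}. We prove it directly, because we need an exact conclusion for functions of uncontrolled growth.\medskip

Further results:\medskip

Braunling \cite{Bra} generalized Quillen's computation for the skew field of Frobenius polynomials over $\overline{\F}_p$ to a category $\mathsf{QD}(X)$ attached to a smooth projective variety $X/\F_q$. His description of the higher $K$-groups assumes Parshin's conjecture. In \S\ref{sec:parshin} we show that the higher Chow groups $\CH_{-r}(X,m)$ are torsion for every variety $X/\F_q$, whenever $r\ge1$ and $m\le r+2$. This makes his description unconditional in degrees $\le3$ for rationally chain connected varieties of any dimension.

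We do not prove the Bass--Tate conjecture for $d\geq3$, nor all of Parshin's conjecture for surfaces. Remark \ref{rmk:count} explains where the method stops.

\section{Preparations}

\textit{Conventions:} We put $k:=\overline{\F}_p$. Until \S\ref{sec:parshin}, varieties are over $k$ and are identified with their $k$-points. A property holds for \emph{general} points if it holds on a dense open subset. In $K^M_3(F)_\Q$ symbols are alternating and ignore roots of unity, and $\{a_1,a_2,a_3\}=0$ if $a_1+a_2+a_3=1$ \cite[\S1]{Mil}.

An \emph{octuple} consists of four pairs $(s_i,t_i)$, $0\le i\le3$, of sections of one line bundle, satisfying
\begin{equation}\label{eq:oct}
s_0t_0+s_1t_1+s_2t_2+s_3t_3=0.
\end{equation}
A \emph{transversal} is a choice of one member from each pair. A \emph{triple} is a choice of one member from each of three pairs; there are $32$ triples. Adding both members of the remaining pair to a triple gives its \emph{quintuple}.

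\subsection{Strategy}
An abelian group is torsion if all its homomorphisms to $\R$ vanish. So fix a surface $X$, a homomorphism $\lambda\colon K_3^M(k(X))\to\R$, and a large space $V$ of sections of a line bundle. For an octuple in $V$, the Steinberg relation gives a linear relation among $32$ values of $\lambda$, one for each triple. We regard it as a functional equation on the variety of octuples. There are three difficulties.

\begin{enumerate}
\item As a function of the sections, $\lambda$ has no regularity and obeys no growth bound. This is the subject of \S\ref{sec:fe}.
\item The octuples must dominate the space of triples. If $h=\dim V$, there are $8h$ unknowns and about $4h$ equations, while a triple has $3h$ parameters. So there is room. But on a surface of general type, four general sections are too few to produce \eqref{eq:oct} by a linear dimension count. We construct one good octuple on $\PP^1\times\PP^1$ in \S\ref{sec:quadric}, and carry it to $X$ by a large power of Frobenius in \S\ref{sec:frob}.
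\item The functional equation only controls general sections, whereas a given symbol is special. In \S\ref{sec:milnor} we therefore require the $s_i$ to be divisible by prescribed sections, and induct on the number of such conditions.
\end{enumerate}

\begin{remark}\label{rmk:count}
For $K_n^M$ in dimension $d$, the count in (2) asks for $2(n+1)-2^d>n$. This fails for $n=d+1$ once $d\ge3$. It also fails for $n=d=2$, so we learn nothing about $K_2(X)$.
\end{remark}

\section{Functional equations over $\overline{\F}_p$}\label{sec:fe}

For a finitely generated field $L/k$ put $\cF(L):=\operatorname{colim}_U\operatorname{Map}(U(k),\R)$, where $U$ runs through the dense open subsets of a variety with function field $L$. For $L\subseteq E$, pullback makes $\cF(L)$ a subspace of $\cF(E)$.

\begin{theorem}\label{thm:fe}
Let $E/k$ be finitely generated and let $L_0,\dots,L_r$ be intermediate fields which are algebraically closed in $E$. Then
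$\cF(L_0)\cap\sum_{j\ge1}\cF(L_j)=\sum_{j\ge1}\cF(L_0\cap L_j)$.
\end{theorem}

Throughout this section, $J$ denotes a non-empty subset of $\{0,\dots,r\}$.

\subsection{Linear algebra}

\begin{lemma}\label{lem:la}
Let $A_0,\dots,A_r$ be subspaces of a finite-dimensional Euclidean space. Let $\E_j$ and $P_J$ be the orthogonal projections onto $A_j$ and $A_J:=\bigcap_{j\in J}A_j$. Suppose that
\[
\|\E_{j_1}\cdots\E_{j_s}-P_{\{j_1,\dots,j_s\}}\|\le\varepsilon<2^{-r-1}
\]
for all sequences of distinct indices. Then $A_0\cap\sum_{j\ge1}A_j=\sum_{j\ge1}A_0\cap A_j$.
\end{lemma}

\begin{proof}
Let $N_J$ be the orthogonal complement of $\sum_{J'\supsetneq J}A_{J'}$ in $A_J$. By descending induction, $A_J=\sum_{J'\supseteq J}N_{J'}$. A vector $v\in N_J$ is fixed by $\E_i$ for $i\in J$ and killed by $P_{J\cup\{j\}}$ for $j\notin J$. Hence $\|\E_jv\|\le\varepsilon\|v\|$ for $j\notin J$.

For $J\ne J'$ we may assume that there is some $j\in J'\setminus J$. Then $|\langle v,v'\rangle|=|\langle\E_jv,v'\rangle|\le\varepsilon\|v\|\|v'\|$ for $v\in N_J$ and $v'\in N_{J'}$. There are fewer than $2^{r+1}$ spaces $N_J$, so their sum is direct. Thus $A_j=\bigoplus_{J\ni j}N_J$, and the claim follows.
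\end{proof}

\subsection{Averaging operators}
We return to the setting of Theorem \ref{thm:fe}. The fields $L_J:=\bigcap_{j\in J}L_j$ are algebraically closed in $E$. Choose a variety $U$ with function field $E$ and morphisms $\pi_J\colon U\to B_J$ inducing $L_J\subseteq E$. After shrinking, we may assume that $\pi_J$ is flat, that it factors through $\pi_j$ for $j\in J$, and that its non-empty geometric fibres are irreducible, of dimension $\delta_J$ say. These properties survive further shrinking of $U$.

Everything is defined over some $\F_{q_0}$, and $q$ will run through the powers of $q_0$. Implied constants depend neither on $q$ nor on the points under consideration. We use the Lang--Weil estimate \cite{LW} in the following form. If $Y$ is the fibre of a fixed morphism over an $\F_q$-point and $\dim Y\le e$, then
\[
\#Y(\F_q)=(c+O(q^{-1/2}))\,q^e,
\]
where $c$ is the number of $e$-dimensional geometric components of $Y$ fixed by Frobenius.

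Let $\E_j$ be the operator on $\ell^2(U(\F_q))$ which averages over the fibres of $\pi_j$. It is an orthogonal projection, and its matrix is doubly stochastic. Define $A_j$ as its image, and $A_J,P_J$ as in Lemma \ref{lem:la}.

For a word $w=(i_1,\dots,i_l)$ with letters in $J$, a \emph{$w$-chain} is a sequence $x_0,\dots,x_l\in U$ with $\pi_{i_\nu}(x_{\nu-1})=\pi_{i_\nu}(x_\nu)$ for all $\nu$. We also call it a $J$-chain. The operator $P_J$ averages over the classes of points joined by $J$-chains inside $U(\F_q)$.

\begin{remark}
These classes can be smaller than the fibres of $\pi_J$. For $p$ odd, consider $U=\{ab=c^2\}\subset\mathbf G_m^3$ with the maps $a$ and $b$. On $U(\F_q)$ the quadratic characters of $a$ and $b$ agree.
\end{remark}

\begin{proposition}\label{prop:avg}
After shrinking $U$ and enlarging $q_0$, the following hold for all $J$.
\begin{enumerate}
\item Any two $k$-points in the same fibre of $\pi_J$ are joined by a $J$-chain.
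\item For every ordering $j_1,\dots,j_s$ of $J$ we have $\|\E_{j_1}\cdots\E_{j_s}-P_J\|\to0$ as $q\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $J$ and an ordering. All properties that we arrange will survive further shrinking, so the finitely many cases can be treated in turn. Put $\delta:=\delta_J$, $Q:=\E_{j_1}\cdots\E_{j_s}$ and $T:=Q^*Q$. Then $0\le T\le1$, and all these operators preserve the fibres of $\pi_J$. Since $QP_J=P_JQ=P_J$, we have $\|Q-P_J\|^{2n}=\|T^n-P_J\|$. So for (2) it suffices to prove $\|T^n-P_J\|\to0$ for a single $n$.

\textit{(Step 1: Chains fill the fibres)} Let $C_w$ be the scheme of $w$-chains. Write $C_w(x)$ for the chains starting at $x$, and $C_w(x,y)$ for those which moreover end at $y$. The map $x_0\colon C_w\to U$ is a tower of flat maps with geometrically irreducible fibres. Hence $C_w$ is irreducible, and $C_w(x)$ is geometrically irreducible of dimension $\delta_w:=\sum_\nu\delta_{i_\nu}$.

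Let $\eta$ be the generic point of $U$, and let $R_w\subseteq U_{\overline E}$ be the closure of the set of endpoints of $C_w(\eta)$. It is irreducible and contains $\eta$. It can only grow when letters are inserted into $w$. Choose $w_0$ such that $R:=R_{w_0}$ has maximal dimension. Then $R_w=R$ for every $w$ containing $w_0$ as a subsequence.

For $j\in J$ the equality $R=R_{jw_0}$ shows that $R$ is defined over the perfect closure of $L_j$. The smallest field of definition of $R$ therefore lies in the perfect closure of $L_J$. As $\eta\in R$, it follows that $R$ contains the geometric generic fibre of $\pi_J$. The opposite inclusion is clear.

Choose $n_0$ such that the word $w_1$ spelling out $T^{n_0}$ contains $w_0$. Then $C_{w_1}\to U\times_{B_J}U$ is dominant. Its restriction to some dense open $G\subseteq C_{w_1}$ has fibres of dimension at most $\delta_{w_1}-\delta$. Replace $U$ by the open set $x_0(G)$. Now every $C_{w_1}(x)$ meets $G$. This survives any shrinking, including the present one: the chains which stay in a neighbourhood of $x$ form a non-empty open subset of the irreducible scheme $C_{w_1}(x)$. In particular, every $C_{w_1}(x)$ dominates the fibre of $\pi_J$ through $x$. Two dense constructible subsets of an irreducible fibre meet, which proves (1).

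\textit{(Step 2: Integrality)} Put $\E_w:=\E_{i_1}\cdots\E_{i_l}$. By Lang--Weil, its matrix entries are
\begin{equation}\label{eq:kernel}
\E_w(x,y)=(1+O(q^{-1/2}))\,q^{-\delta_w}\,\#C_w(x,y)(\F_q).
\end{equation}
Write $T^{n_0}=\Gamma+\Delta$, where $\Gamma$ collects the chains in $G$ and $\Delta$ the others. Both matrices are non-negative. The entries of $\Gamma$ are $O(q^{-\delta})$, and the row sums of $\Delta$ are $O(q^{-1})$. For $N:=n_0(\delta+1)$ we have
\[
T^N=\Delta^{\delta+1}+\sum_{i=0}^{\delta}\Delta^i\,\Gamma\,T^{n_0(\delta-i)}.
\]
Thus the entries of $T^N$ are $O(q^{-\delta})$. The same bound holds for $\E_w$ whenever $w$ is \emph{long}, meaning that it contains the word of $T^N$ as a block.

Applying this bound and \eqref{eq:kernel} over large fields gives $\dim C_w(x,y)\le\delta_w-\delta$ for all $x,y$. So for each long word $w$,
\begin{equation}\label{eq:int}
q^\delta\,\E_w(x,y)=c_w(x,y)+O(q^{-1/2}),
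\end{equation}
where the bounded integer $c_w(x,y)$ counts the Frobenius-fixed geometric components of $C_w(x,y)$ of dimension $\delta_w-\delta$.

\textit{(Step 3: Invariance on average)} For fixed $x$, the numbers $q^\delta T^n(x,x)$ with $n\geq N$ are non-negative and bounded. They are non-increasing in $n$, and so are their successive differences. By \eqref{eq:int}, two consecutive ones among the first boundedly many differ by $O(q^{-1/2})$. Hence there is $n_1\ge N$, independent of $x$ and $q$, with
\[
q^\delta\,\bigl(T^n(1-T)\bigr)(x,x)=O(q^{-1/2})\qquad\text{for all }n\ge n_1.
\]
Put $M:=T^{n_1}$. Applying the factors of $Q$ to a vector $v$ one at a time, Pythagoras and Cauchy--Schwarz give $\|(1-\E_j)v\|^2\le s\langle(1-T)v,v\rangle$ for $j\in J$. So on each fibre of $\pi_J$ the squared Hilbert--Schmidt norm of $(1-\E_j)M$ is at most $s\operatorname{tr}(M^2(1-T))=O(q^{-1/2})$. In other words,
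\[
D_j(x):=q^\delta\sum_y\bigl((1-\E_j)M\bigr)(x,y)^2=q^\delta\bigl(M^2-2\E_jM^2+\E_jM^2\E_j\bigr)(x,x)
\]
has mean value $O(q^{-1/2})$ on $U(\F_q)$.

\textit{(Step 4: Invariance at every point)} By \eqref{eq:int} we have $D_j(x)=d_j(x)+O(q^{-1/2})$, where $d_j(x)$ is a fixed integral combination of three numbers $c_w(x,x)$. Over a dense open $U'\subseteq U$, the components counted by these numbers are the fibres of finite \'etale covers. Thus $d_j(x)$ is a class function of the Frobenius of $x$ in a finite Galois cover of $U'$. After enlarging $q_0$, this cover is geometrically connected. By Chebotarev's theorem every conjugacy class then has positive limiting density, so Step 3 forces the class function to vanish. We obtain
\begin{equation}\label{eq:point}
D_j(x)=O(q^{-1/2})\qquad\text{for all }x\in U'(\F_q),\ j\in J.
\end{equation}
Replace $U$ by $U'$, or by any smaller dense open set. For a remaining point $x$, this changes the row $\E_w(x,\cdot)$ by $O(q^{-1/2})$ in $\ell^1$-norm, since only a proper closed subset of $C_w(x)$ is lost. For long $w$ both the old and the new entries are $O(q^{-\delta})$. So the squared $\ell^2$-norm of the change is $O(q^{-\delta-1/2})$. Therefore \eqref{eq:point} holds for the new operators, now at every point of $U(\F_q)$. Steps 1 and 2 remain valid as well.

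\textit{(Step 5: Conclusion)} Put $\kappa_x:=q^{\delta/2}M(x,\cdot)$. If $\pi_j(x)=\pi_j(y)$, the rows of $\E_jM$ at $x$ and $y$ coincide, so $\|\kappa_x-\kappa_y\|=O(q^{-1/4})$ by \eqref{eq:point}. On the other hand, for any $x,y$ the number
\[
\|\kappa_x-\kappa_y\|^2=q^\delta\bigl(M^2(x,x)-2M^2(x,y)+M^2(y,y)\bigr)
\]
is within $O(q^{-1/2})$ of an integer. So for large $q$, the inequality $\|\kappa_x-\kappa_y\|<1/2$ implies $\|\kappa_x-\kappa_y\|=O(q^{-1/4})$, and it defines a transitive relation. Hence it holds whenever $x$ and $y$ are joined by a $J$-chain in $U(\F_q)$, of whatever length.

It follows that every row of $M-P_JM=M-P_J$ has norm $O(q^{-\delta/2-1/4})$. A fibre of $\pi_J$ has $O(q^\delta)$ rational points, so $\|M-P_J\|=O(q^{-1/4})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fe}]
One inclusion is obvious. For the other, suppose $f_0=f_1+\dots+f_r$ with $f_j\in\cF(L_j)$. Choose $U$ as in Proposition \ref{prop:avg}, and so small that this identity holds on $U(k)$ with each $f_j$ constant on the fibres of $\pi_j$.

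Let $\Sigma\subset U(k)$ be finite. Join any two of its points in the same fibre of some $\pi_{\{0,j\}}$ by a $\{0,j\}$-chain. Take $q$ large and such that $\Sigma$ and all these chains are rational over $\F_q$. By Lemma \ref{lem:la}, on $U(\F_q)$ we can write $f_0=\sum_{j\geq1} g_j$ with $g_j\in A_0\cap A_j$. On $\Sigma$, the function $g_j$ factors through $\pi_{\{0,j\}}$.

So every finite subsystem of the linear equations $f_0(x)=\sum_jg_j(\pi_{\{0,j\}}(x))$, $x\in U(k)$, is solvable. Each equation involves finitely many unknowns, so the whole system is solvable.
\end{proof}

\section{Octuples on $\PP^1\times\PP^1$}\label{sec:quadric}

Let $S:=\PP^1\times\PP^1$, with coordinates $(x_0:x_1)$ and $(y_0:y_1)$, and let $R_{a,b}$ be the space of forms of bidegree $(a,b)$. Fix $\mu:=23$ and put
\[
\alpha=x_0^\mu y_0^\mu,\qquad\beta=x_1^\mu y_1^\mu,\qquad\gamma=x_0^\mu y_1^\mu,\qquad\delta=x_1^\mu y_0^\mu.
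\]
We have $\alpha\beta=\gamma\delta$, and the ideal $(\alpha,\beta,\gamma,\delta)$ contains $R_{2\mu-1,2\mu-1}$. A fifth form improves this.

\begin{lemma}\label{lem:cross}
For general $z\in R_{\mu,\mu}$ the ideal $(\alpha,\beta,\gamma,\delta,z)$ contains $R_{2\mu-3,2\mu-3}$.
\end{lemma}

\begin{proof}
Index monomials by the exponents of $x_1$ and $y_1$. A linear form $\omega$ on $R_{43,43}$ which kills $(\alpha,\beta,\gamma,\delta)$ is an array $(\omega_{ij})_{0\le i,j\le43}$ supported on the cross where $i$ or $j$ lies in $\{21,22\}$. The forms $z$ with $\omega(zR_{20,20})=0$ make up a linear subspace whose codimension is the rank of
\[
\Omega=(\omega_{a+i,\,b+j}),\qquad(a,b)\in[0,23]^2,\quad(i,j)\in[0,20]^2.
\]
The cross consists of a central $2\times2$ block and eight arms of length $21$. Each arm defines an $11\times11$ Hankel matrix. Let $\rho$ be the largest of their ranks. Square Hankel matrices of rank $\le\rho$ form a variety of dimension at most $2\rho$ \cite[\S1.3]{IK}. So the arrays $\omega\neq0$ with a given $\rho$ form, up to scaling, a set of dimension at most $16\rho+3$. It suffices to show that $\operatorname{rank}\Omega>16\rho+3$.

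Consider the arm $(\omega_{c,l})_{0\le l\le20}$, where $c\in\{21,22\}$. Restrict $\Omega$ to $b,j\in[0,10]$ and $a=c-i'$ with $i'\in[0,20]$. Then $b+j\notin\{21,22\}$. The submatrix is therefore block bidiagonal in $(i',i)$, and its $21$ diagonal blocks equal the Hankel matrix of the arm. For the arm $(\omega_{c,l})_{23\le l\le43}$ use $b\in[13,23]$ and $j\in[10,20]$ instead. The other arms are symmetric. Thus $\operatorname{rank}\Omega\ge21\rho$, which is enough if $\rho\ge1$.

If $\rho=0$, then $\omega$ lives on the central block. Its lexicographically largest non-zero entry gives a triangular submatrix of $\Omega$ of rank $21^2>3$.
\end{proof}

\begin{definition}
A tuple in $R_{\mu,\mu}$ is \emph{strong} if the ideal it generates contains $R_{2\mu-2,2\mu-2}$.
\end{definition}

\begin{proposition}\label{prop:base}
There is an octuple $(\sigma_i,\tau_i)$ in $R_{\mu,\mu}$ with the following properties.
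\begin{enumerate}
\item[(a)] The four members of any transversal are linearly independent, their divisors are integral, and no three of them have a common zero.
\item[(b)] Every quintuple is strong.
\item[(c)] For any transversal $(\xi_0,\dots,\xi_3)$ there is a two-dimensional space of syzygies $v\in R_{\mu,\mu}^4$, $\sum\xi_iv_i=0$, such that $(\xi_0,\dots,\xi_3,v_0)$ is strong for each of its non-zero members.
\end{enumerate}
\end{proposition}

\begin{proof}
\textit{(Step 1)} Let $\mathcal U\subset R_{\mu,\mu}^4$ be the open set of quadruples $s$ whose ideal contains $R_{2\mu-1,2\mu}$. It contains $(\alpha,\beta,\gamma,\delta)$ and is stable under permutations. The syzygies of $s$ of bidegree $(\mu,\mu)$, resp.\ $(\mu-1,\mu)$, form a vector bundle $\mathcal Z$, resp.\ $\mathcal Z'$, over $\mathcal U$. Thus $\mathcal Z$ is an irreducible open subset of the scheme of all octuples.

For general $z$, both $(\alpha,\gamma,\delta,z)$ and $(\beta,\gamma,\delta,z)$ lie in $\mathcal U$. So the octuple $s=(\alpha,\gamma,\delta,z)$, $t=(\beta,-\delta,0,0)$ lies in $\mathcal Z$ and in its image under the swap $s_0\leftrightarrow t_0$. Hence the closure of $\mathcal Z$ is stable under all swaps and all permutations of the pairs. Every transversal of a general point of $\mathcal Z$ is therefore a general quadruple. This gives (a).

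\textit{(Step 2)} The quadruple $s=(\alpha,\gamma,\delta,z)$ has the syzygy $t'=(x_1^{\mu-1}y_1^\mu,-x_1^{\mu-1}y_0^\mu,0,0)$, and $x_1t_0'=\beta$. By Lemma \ref{lem:cross} the ideal $(s,t_0')$ contains $R_{2\mu-3,2\mu-2}$. This is an open condition on $\mathcal Z'$. So a general $s$ has a syzygy $t'$ with this property.

On every line $u=0$ with $0\ne u\in R_{1,0}$, a general $s$ has no common zero and spans a space of dimension at least three. Indeed, spanning less on a given line is a condition of codimension $2(\mu-1)>1$. The syzygy bundle of $s$ on the line is $\bigoplus_{i=1}^3\cO(-\mu-e_i)$, where $e_i\geq0$, $\sum e_i=\mu$, and at most one $e_i$ is zero. So all $e_i\le\mu-1$, and $s$ generates the forms of degree $2\mu-2$ on the line. Moreover, the ideal $(s,ut_0')$ contains $uR_{2\mu-3,2\mu-2}$. Hence $(s,ut_0')$ is strong for every $u\neq0$.

This proves (c) for a general quadruple. It also shows that $(s,t_0)$ is strong at some point of $\mathcal Z$, hence at the general one. By the symmetry in Step 1, a general point of $\mathcal Z$ satisfies (b) and (c).
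\end{proof}

We fix this octuple $(\sigma_i,\tau_i)$ from now on.

\section{Octuples on an arbitrary surface}\label{sec:frob}

Let $X$ be an integral surface with a finite surjection $X\to S$. Let $\cL$ be the pullback of $\cO(\mu,\mu)$, put $V_m:=H^0(X,\cL^m)$, and view $R_{\mu,\mu}$ inside $V_1$. The phrase ``for $m\gg0$'' will mean ``for all sufficiently large powers $m$ of $p$''.

\subsection{Frobenius powers}
The following notion is a simple form of Frobenius ampleness for the syzygy bundle; compare \cite{Ara}.

\begin{definition}
Sections $\xi_1,\dots,\xi_l\in V_1$ are \emph{abundant} on an integral closed subscheme $W\subseteq X$ if for every coherent $\cO_W$-module $\cG$ the map
\[
(\xi_1^m,\dots,\xi_l^m)\colon H^0(\cG\otimes\cL^m)^{l}\longrightarrow H^0(\cG\otimes\cL^{2m})
\]
is surjective for $m\gg0$.
\end{definition}

By Serre vanishing, the sheaves for which this map is surjective for $m\gg0$ are closed under quotients and extensions.

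\begin{lemma}\label{lem:ab}
\begin{enumerate}
\item A strong tuple is abundant on every $W$. The necessary size of $m$ depends only on $\cG$, not on the tuple.
\item Sections without a common zero on $W$ are abundant on $W$ if $W$ is a point. Three such sections are abundant on a curve $W$ if they are linearly independent on $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{(1)} The pushforward of $\cG$ to $S$ is a quotient of a sum of sheaves $\cO(-i,-i)$ with $i\geq0$, so it suffices to treat these. For $m\ge i$, each monomial of bidegree $(2\mu m-i,2\mu m-i)$ is divisible by the $m$-th power of a monomial of bidegree $(2\mu-2,2\mu-2)$. That power lies in the ideal $(\xi_1^m,\dots,\xi_l^m)$, since $m$ is a power of $p$.

\textit{(2)} Sheaves with finite support present no problem. If $W$ is a curve with normalization $C$, any $\cG$ receives a map with finitely supported cokernel from a sum of pushforwards of line bundles on $C$. So let $\cG$ be a line bundle on $C$.

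After a linear change, $\xi_1$ and $\xi_2$ have a non-zero divisor $D$ of common zeros on $C$. They define a base-point-free pencil in $\cL(-D)$, so $\cL(-D)$ has positive degree. The Koszul sequence of $\xi_1^m,\xi_2^m$ is
\[
0\to\cG(mD)\to(\cG\otimes\cL^m)^2\to\cG\otimes\cL^{2m}(-mD)\to0.
\]
Hence for $m\gg0$ these two sections generate $H^0(\cG\otimes\cL^{2m}(-mD))$. The section $\xi_3^m$ generates the rest, because it is invertible on $mD$ and $H^1(\cG\otimes\cL^m(-mD))=0$.
\end{proof}

\begin{lemma}\label{lem:pert}
Let $\xi_1,\dots,\xi_l\in V_1$, and let each $c_\nu$ be either $1$ or a non-zero element of $V_1$. Suppose that on every integral closed $W\subseteq X$, the $\xi_\nu$ with $c_\nu|_W\ne0$ are abundant. Then $V_{2m}=\sum_\nu\xi_\nu^mc_\nu V_{m-\deg c_\nu}$ for $m\gg0$.
\end{lemma}

\begin{proof}
We prove the corresponding statement for every coherent sheaf $\cG$ in place of $\cO_X$, by induction on the dimension of the support. It is stable under extensions, so we may take $\cG$ torsion-free on an integral $W$. Let $c$ be the product of the $c_\nu$ with $c_\nu|_W\neq0$, of degree $e$ say. By abundance for $\cG\otimes\cL^{-e}$, the sum in question contains $c\,H^0(\cG\otimes\cL^{2m-e})$. By induction and Serre vanishing it also surjects onto $H^0(\cG/c\cG\otimes\cL^{2m})$.
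\end{proof}

\subsection{The variety of octuples}
Let $a_1,a_2,a_3\in V_1$ satisfy $\sigma_i^2\in a_iV_1$. For $I\subseteq\{1,2,3\}$ put
\[
T_i:=\begin{cases}a_iV_{m-1}&\text{if }i\in I,\\V_m&\text{if }i\notin I,\end{cases}
\qquad B_I:=T_1\times T_2\times T_3.
\]
Let $\mathcal X_I$ be the scheme of octuples in $V_m$ with $(s_1,s_2,s_3)\in B_I$. For $j\in\{1,2,3\}\setminus I$ it carries two actions of $\mathbf G_a$, which we call the \emph{$j$-moves}:
\[
(s_j,t_0)\mapsto(s_j+\theta s_0,\,t_0-\theta t_j)\qquad\text{and}\qquad(s_j,s_0)\mapsto(s_j+\theta t_0,\,s_0-\theta t_j).
\]
Each move fixes the other six sections. Since $\mathbf G_a$ is connected, it preserves each irreducible component.

\begin{proposition}\label{prop:Z}
For $m\gg0$ there is an irreducible component $Z$ of $\mathcal X_I$ with the following properties.
\begin{enumerate}
\item For each triple, the projection from $Z$ to the linear space in which that triple ranges is dominant.
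\item There is a dense open $Z^\circ\subseteq Z$, smooth over $B_I$, such that for every non-zero linear form $\chi$ on $V_m$, neither $\chi(s_0)$ nor $\chi(t_0)$ vanishes on a non-empty open subset of a fibre of $Z^\circ\to B_I$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textit{(1)} The point $z:=(\sigma_i^m,\tau_i^m)$ lies in $\mathcal X_I$. Fix a triple, and differentiate \eqref{eq:oct} at $z$ with respect to the five variables outside it. The image of this differential is $\sum\xi^mc\,V_{m-\deg c}$. Here $\xi$ runs through the corresponding quintuple of $(\sigma_i,\tau_i)$, and $c=a_i$ if $\xi=\tau_i$ with $i\in I$, while $c=1$ otherwise. We check the hypothesis of Lemma \ref{lem:pert}.

Given $W$, let $I_W:=\{i\in I:a_i|_W=0\}$. If $I_W$ is empty, use Proposition \ref{prop:base}(b) and Lemma \ref{lem:ab}(1). Otherwise $W$ is a point or a curve. Form a transversal by taking $\xi_i=\sigma_i$ for $i\in I_W$, and taking $\xi_i$ from the quintuple for $i\notin I_W$. The former sections vanish on $W$. So by Proposition \ref{prop:base}(a) the latter have no common zero on $W$, and their coefficients $c$ do not vanish identically on $W$. If $W$ is a curve, it maps onto the integral curve $\sigma_i=0$ in $S$ for $i\in I_W$. Then $I_W$ has one element, and the other three $\xi_i$ are linearly independent on $W$. So Lemma \ref{lem:ab}(2) applies.

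Thus the differential is onto $V_{2m}$ for $m\gg0$. Hence $\mathcal X_I$ is smooth at $z$, and so are all $32$ projections. Let $Z$ be the component through $z$.

\textit{(2)} Let $Y$ be the fibre of $\mathcal X_I\to B_I$ through $z$. It is smooth at $z$; let $Y_0$ be its component through $z$. Suppose that $\chi(s_0)$ vanishes on $Y_0$. We show that $\chi=0$.

The points of $Y$ with $s_0=\sigma_0^m$ form a linear space through $z$, so they lie in $Y_0$. The $m$-th powers of the syzygies of $(\sigma_0,\dots,\sigma_3)$ from Proposition \ref{prop:base}(c) form a plane $\Lambda$ in this linear space. Put $N:=V_{2m}/\sum_{i=0}^3\sigma_i^mV_m$. By Lemma \ref{lem:ab}(1), for $m\gg0$ multiplication by $t_0$ is a surjection $V_m\to N$ for \emph{all} $0\ne t\in\Lambda$.

In particular $Y$ is smooth at each such point, and its tangent space there projects, in the coordinate $s_0$, onto the kernel of this surjection. So $\chi$ kills that kernel, and $\chi=\omega_t\circ t_0$ for a unique $\omega_t\in N^*$. Therefore the constant section $\chi$ of $V_m^*\otimes\cO$ on the line $\PP(\Lambda)$ lies in the subbundle $N^*\otimes\cO(-1)$. This subbundle has no non-zero sections, so $\chi=0$.

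It follows that for large $\nu$, the map sending $\chi$ to the $\nu$-jet of $\chi(s_0)$ along the fibre is injective at $z$. On the smooth locus of $Z\to B_I$ these jets form a vector bundle, so the map is injective on a neighbourhood of $z$. For $\chi(t_0)$, argue in the same way with the transversal $(\tau_0,\sigma_1,\sigma_2,\sigma_3)$.
\end{proof}

Let $L_0$ be the algebraic closure of $k(B_I)$ in $k(Z)$. For $j\notin I$ put $B_I^j:=\prod_{i\ne j}T_i$.

\begin{lemma}\label{lem:inv}
If $e\in L_0$ is invariant under one of the two $j$-moves, then $e$ is algebraic over $k(B_I^j)$.
\end{lemma}

\begin{proof}
We treat the first move; the second is the same with $t_0$ in place of $s_0$. The extension $k(Z)/k(B_I)$ is separable. After shrinking we may therefore factor $Z^\circ\to\widetilde B\to B_I$, where the first map is surjective, the second is \'etale, $k(\widetilde B)=L_0$, and $e$ is regular on $\widetilde B$.

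Suppose that $e$ is transcendental over $k(B_I^j)$. Then $e$ is non-constant on some connected component $\Theta$ of a fibre of $\widetilde B\to B_I^j$. Note that $\Theta$ is \'etale over $T_j=V_m$. Write $e|_\Theta=e_1^{p^\nu}$ with $de_1\ne0$, and choose $b\in\Theta$ such that $\chi:=de_1(b)\in V_m^*$ is non-zero.

For any point of $Z^\circ$ above $b$, the germ of its orbit maps to $\Theta$ with tangent vector $s_0$. The function $e$, and hence $e_1$, is constant along it. So $\chi(s_0)=0$ on the whole fibre above $b$. This contradicts Proposition \ref{prop:Z}(2).
\end{proof}

\section{Milnor $K$-theory}\label{sec:milnor}

\subsection{Vanishing of symbols}
We keep the notation of \S\ref{sec:frob} and fix a homomorphism $\lambda\colon K_3^M(k(X))\to\R$. For non-zero $x,y_1,y_2,y_3\in V_m$ put
\[
f_x(y_1,y_2,y_3):=\lambda\{y_1/x,\,y_2/x,\,y_3/x\}.
\]
This is alternating in the $y_i$. For any non-zero $x_*\in V_m$, multilinearity gives
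\begin{equation}\label{eq:cocycle}
f_x(y_1,y_2,y_3)=f_{x_*}(y_1,y_2,y_3)-f_{x_*}(x,y_2,y_3)-f_{x_*}(y_1,x,y_3)-f_{x_*}(y_1,y_2,x).
\end{equation}

\begin{proposition}\label{prop:gen}
For $m\gg0$ and every $I\subseteq\{1,2,3\}$, we have $f_x(y)=0$ for general $(x,y)\in V_m\times B_I$.
\end{proposition}

\begin{proof}
Fix $m$ such that Proposition \ref{prop:Z} holds for all $I$, and induct on $\#I$. By the induction hypothesis we can choose $x_*$ such that $f:=f_{x_*}$ vanishes at the general point of $B_{I'}$ for all $I'\subsetneq I$.

\textit{(Step 1: The functional equation)} At a general point of $Z$, the non-zero functions $w_i:=s_it_i/x_*^2$ have sum zero. Hence
\[
0=\lambda\{w_1/w_0,\,w_2/w_0,\,w_3/w_0\}=\sum_{j=0}^3(-1)^j\lambda\{w_0,\dots,\widehat{w_j},\dots,w_3\}.
\]
Expanding $w_i=(s_i/x_*)(t_i/x_*)$, we obtain
\begin{equation}\label{eq:fe}
\sum_{\text{triples}}\pm f(\text{triple})=0.
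\end{equation}
Consider a triple which does not contain $s_i$ for all $i\in I$. Up to order it ranges in some $B_{I'}$ with $I'\subsetneq I$. By Proposition \ref{prop:Z}(1), its term vanishes at the general point of $Z$. So we may drop all these terms from \eqref{eq:fe}. Among the remaining triples is $(s_1,s_2,s_3)$.

\textit{(Step 2: The other triples)} Every other remaining triple is fixed by a $j$-move for some $j\in\{1,2,3\}\setminus I$. Indeed:
\begin{itemize}
\item If it omits the pair $0$, it contains some $t_j$, and $j\notin I$. The first $j$-move fixes it.
\item If it omits a pair $j\neq0$, then $j\notin I$. The first $j$-move fixes it if it contains $s_0$, and the second if it contains $t_0$.
\end{itemize}
Let $L_\nu$ be the algebraic closure in $k(Z)$ of the field generated by the coordinates of such a triple. As $\mathbf G_a$ is connected, the move fixes $L_\nu$ pointwise. By Lemma \ref{lem:inv}, $L_0\cap L_\nu$ lies in the algebraic closure $M_j$ of $k(B_I^j)$ in $L_0$. Now Theorem \ref{thm:fe}, applied to \eqref{eq:fe}, shows that
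\[
f|_{B_I}=\sum_{j\notin I}g_j\quad\text{in }\cF(L_0),\qquad\text{with }g_j\in\cF(M_j).
\]
Take the mean of this identity over the general fibres of $\widetilde B\to B_I$. This does not change the left side. Since $B_I=B_I^j\times V_m$, the ring $M_j\otimes_{k(B_I^j)}k(B_I)$ is a subfield of $L_0$. So the mean of $g_j$ is its mean over the fibres of the cover of $B^j_I$ defined by $M_j$. Hence we may assume $g_j\in\cF(k(B_I^j))$, that is, $g_j$ does not depend on $y_j$.

\textit{(Step 3: Conclusion)} Regard the $y_i$ with $i\in I$ as parameters. For an alternating function $\psi$ of general elements of $V_m$, let $\partial\psi(v_0,\dots,v_l):=\sum_\nu(-1)^\nu\psi(v_0,\dots,\widehat{v_\nu},\dots,v_l)$. Let $\varphi$ be $f|_{B_I}$, viewed as an alternating function of the $y_j$ with $j\notin I$.

If $I=\{1,2,3\}$, Step 2 says that $\varphi=0$ at general points. Otherwise, antisymmetrizing the result of Step 2 gives $\varphi=\partial\psi$ at general points, for some $\psi$. In either case $\partial\varphi=0$ at general points.

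Finally, consider the right side of \eqref{eq:cocycle} for general $(x,y)$. The terms in which $x$ replaces some $y_i$ with $i\in I$ vanish by the choice of $x_*$. The other terms add up to $\partial\varphi(x,(y_j)_{j\notin I})=0$.
\end{proof}

\begin{corollary}\label{cor:sym}
If $a_i,a_i'\in V_1$ satisfy $a_ia_i'=\sigma_i^2$ for $i=1,2,3$, then $\{a_1/a_1',a_2/a_2',a_3/a_3'\}$ is torsion in $K_3^M(k(X))$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop:gen} with $I=\{1,2,3\}$ to the eight choices $b_i\in\{a_i,a_i'\}$, using the same $m$. We find $x\in V_m$ and $u_1,u_2,u_3\in V_{m-1}$ such that $f_x(b_1u_1,b_2u_2,b_3u_3)=0$ for all eight. The alternating sum of these eight values is $\lambda\{a_1/a_1',a_2/a_2',a_3/a_3'\}$, and $\lambda$ was arbitrary.
\end{proof}

\subsection{The main theorem}
It remains to bring an arbitrary symbol into this shape.

\begin{lemma}\label{lem:move}
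Let $F/k$ be finitely generated of transcendence degree two. Then $K_3^M(F)_\Q$ is spanned by symbols $\{f_1,f_2,f_3\}$ such that, on some smooth projective model of $F$, the supports of the three divisors have pairwise no common component and have no point common to all three.
\end{lemma}

\begin{proof}
Given any symbol $\{f_1,f_2,f_3\}$, choose a smooth projective model $Y$ on which the divisors of the $f_i$ are supported on a strict normal crossings divisor. Let $W$ be the $\Q$-vector space on its components. Choose a basis of the image of $W$ in $\operatorname{Pic}(Y)_\Q$. For each $\nu=1,2,3$, represent this basis by combinations of general very ample curves, using new curves for each $\nu$. By Bertini's theorem, all the curves together still have strict normal crossings.

We obtain linear maps $r_\nu\colon W\to\operatorname{Div}(Y)_\Q$ which preserve classes and factor through $\operatorname{Pic}(Y)_\Q$. Then $p_\nu:=1-r_\nu$ takes values in the space $F^\times\otimes\Q$ of principal $\Q$-divisors, and fixes the principal elements of $W$.

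The antisymmetrization of $\operatorname{div}f_1\otimes\operatorname{div}f_2\otimes\operatorname{div}f_3$ is a combination of tensors $D\otimes D'\otimes D''$ of three distinct components. It is fixed by $p_1\otimes p_2\otimes p_3$. So $6\{f_1,f_2,f_3\}$ is a combination of the symbols $\{p_1D,p_2D',p_3D''\}$, which have the required form.
\end{proof}

\begin{theorem}\label{thm:main}
Let $F$ be a field of transcendence degree at most two over $\F_p$. Then $K_3^M(F)$ is torsion, and $K_n^M(F)=0$ for $n\ge4$.
\end{theorem}

\begin{proof}
\textit{(Step 1)} Milnor $K$-theory commutes with filtered colimits. Rationally it is injective along finite extensions, by the norm, and it is injective along $F\subset F(t)$. So for the first claim we may take $F=k(Y)$ with $Y$ a smooth projective surface, and consider a symbol $\{f_1,f_2,f_3\}$ as in Lemma \ref{lem:move}.

Let $H$ be a sufficiently ample line bundle on $Y$. Adding a general curve to both the zero divisor and the pole divisor of $f_i$, we can write $f_i=g_i/g_i'$ with $g_i,g_i'\in H^0(Y,H)$, in such a way that the three products $g_ig_i'$ have no common zero. These products define a finite map $Y\to\PP^2$. Likewise, $(\sigma_1:\sigma_2:\sigma_3)$ defines a finite map $S\to\PP^2$.

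Let $X$ be an irreducible component of $Y\times_{\PP^2}S$ which dominates $\PP^2$, with its reduced structure. It is finite and surjective over both $Y$ and $S$. On $X$ we have $\cL=H^2$ and $\sigma_i=g_ig_i'$. Apply Corollary \ref{cor:sym} with $a_i=g_i^2$ and $a_i'=(g_i')^2$. It shows that $\{f_1^2,f_2^2,f_3^2\}$ is torsion over $k(X)$. Taking the norm, $\{f_1,f_2,f_3\}$ is torsion over $F$.

\textit{(Step 2)} Now $K_n^M(F)$ is torsion for all $n\ge3$, since it is generated by symbols. It has no $p$-torsion by Izhboldin's theorem \cite{Izh}. For $\ell\ne p$, the norm residue theorem \cite{Voe} shows that its $\ell$-primary part is a quotient of $H^{n-1}(F,\Q_\ell/\Z_\ell(n))$. We may assume that $F$ is finitely generated, with constant field $\F_q$. The field $Fk$ has $\ell$-cohomological dimension at most two, so this group vanishes for $n\ge5$.

For $n=4$ we use an argument of Tate. The group in question is the group of Frobenius coinvariants of
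\[
H^2(Fk,\Q_\ell/\Z_\ell(4))=K_2^M(Fk)\otimes\Q_\ell/\Z_\ell(2).
\]
This is a filtered colimit of modules $N\otimes\Q_\ell/\Z_\ell(2)$, where $N$ is finitely generated and Frobenius acts on $N$ with finite order. Frobenius has no eigenvalue $1$ on $N\otimes\Q_\ell(2)$. So the coinvariants vanish.
\end{proof}

\begin{corollary}
Let $F$ be any field of characteristic $p$. Then $f_1,f_2,f_3\in F^\times$ are algebraically dependent over $\F_p$ if and only if $\{f_1,f_2,f_3\}$ is torsion in $K_3^M(F)$.
\end{corollary}

\begin{proof}
If they are dependent, apply the theorem to $\F_p(f_1,f_2,f_3)$. If not, there is a valuation $v\colon F^\times\to\Gamma$ such that the $v(f_i)$ are linearly independent. The symbol then has non-zero image under the induced map $K_3^M(F)\to\bigwedge^3\Gamma_\Q$.
\end{proof}

\section{Parshin's conjecture -- revisited}\label{sec:parshin}

We write $\CH_i(X,m)$ for Bloch's higher Chow groups indexed by dimension, so that $\CH_i(X,m)=\CH^{d-i}(X,m)$ if $X$ has pure dimension $d$. For $X$ smooth and projective over $\F_q$, the groups $\CH_i(X,m)_\Q$ are the weight pieces of $K_m(X)_\Q$.

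\begin{theorem}\label{thm:chow}
Let $X$ be a separated scheme of finite type over $\F_q$. Then $\CH_{-r}(X,m)_\Q=0$ for all $r\ge1$ and $m\le r+2$.
\end{theorem}

\begin{proof}
In the niveau spectral sequence, a point $x\in X$ of dimension $j$ contributes the motivic cohomology group $H^{2j+2r-m}(\kappa(x),\Q(j+r))$. It vanishes unless the degree is at most the weight, that is, unless $j\le m-r\le2$. For $j=0$ and $j=1$ it vanishes by the theorems of Quillen \cite{Qui} and Harder \cite{Har}, since the weight exceeds $j$. For $j=2$ we have $m=r+2$, and the group is $K^M_{r+2}(\kappa(x))_\Q$. This is zero by Theorem \ref{thm:main}.
\end{proof}

The new case here is $m=r+2$. We apply it to Frobenius semi-linear endomorphisms. Let $X/\F_q$ be smooth, projective and geometrically connected, with $q$-Frobenius $\Fr$. Following \cite[\S5]{Bra}, let $\mathsf{QD}(X)$ be the quotient of the category of coherent right $\cO_X[\Fr]$-modules by the category $\mathsf{CohCart}(X)$ of coherent Cartier modules. Let $\mathsf{\acute Et}_c(X)$ be the category of constructible \'etale sheaves of $\F_q$-vector spaces. By \cite[\S4.2 and \S5]{Bra} there are long exact sequences
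\begin{gather*}
\cdots\to K_m(X)\to K_m(\mathsf{CohCart}(X))\to K_m(\mathsf{\acute Et}_c(X))\to\cdots,\\
\cdots\to K_m(\mathsf{CohCart}(X))\xrightarrow{(1-\Fr_*)\circ U}K_m(X)\to K_m(\mathsf{QD}(X))\to\cdots.
\end{gather*}
Here $U$ forgets the Cartier operator, and it splits the first sequence. Moreover, $K_m(\mathsf{\acute Et}_c(X))$ is torsion for $m\ge1$.

\begin{corollary}
Suppose in addition that $X$ is geometrically rationally chain connected, for example a Fano variety. Then $\CH_0(X,m)_\Q=0$ for $1\le m\le3$, and
\[
K_m(\mathsf{QD}(X))_\Q=\begin{cases}\Q&\text{if }m=0,\\ \Q\oplus K_0(\mathsf{\acute Et}_c(X))_\Q&\text{if }m=1,\\0&\text{if }m=2,3.\end{cases}
\]
\end{corollary}

\begin{proof}
Let $d=\dim X$. By Bloch and Srinivas \cite{BS}, the diagonal is rationally equivalent, with $\Q$-coefficients, to $X\times z+\Gamma$. Here $z$ is a zero-cycle, and $\Gamma$ is supported on $D\times X$ for a divisor $D$. Let $D'$ be a smooth projective alteration of $D$ \cite{dJ}. On $\CH_0(X,m)_\Q$ the first summand acts through $\CH_0(\operatorname{Spec}\F_q,m)_\Q$, and the second through $\CH_{-1}(D',m)_\Q$. Both groups vanish for $1\le m\le3$, the latter by Theorem \ref{thm:chow}. This gives the first claim, and we also get $\CH_0(X)_\Q=\Q$.

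The map $\Fr^*$ acts as $q^j$ on the weight $j$ part of $K_m(X)_\Q$. The composite $\Fr_*\Fr^*$ is multiplication by a class of rank $q^d$. So $\Fr_*$ is triangular for the weight filtration, and acts as $q^{i}$ on the graded piece $\CH_i(X,m)_\Q$. Hence $1-\Fr_*$ is bijective on $K_m(X)_\Q$ for $1\le m\le3$, and has one-dimensional kernel and cokernel for $m=0$. The two exact sequences now give the formula.
\end{proof}

\begin{thebibliography}{Gre23}
\bibitem[Ara04]{Ara} D. Arapura, \emph{Frobenius amplitude and strong vanishing theorems for vector bundles}, Duke Math. J. \textbf{121} (2004).
\bibitem[BT73]{BT} H. Bass and J. Tate, \emph{The Milnor ring of a global field}, Algebraic $K$-theory II, Lecture Notes in Math. 342, Springer, 1973, 349--446.
\bibitem[BS83]{BS} S. Bloch and V. Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. \textbf{105} (1983).
\bibitem[Bra16]{Bra} O. Braunling, \emph{$K$-theory of semi-linear endomorphisms via the Riemann--Hilbert correspondence}, arXiv:1610.00540.
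\bibitem[CH21]{CH} A. Chevalier and E. Hrushovski, \emph{Piecewise interpretable Hilbert spaces}, arXiv:2110.05142.
\bibitem[D\'eg24]{Deg} F. D\'eglise, \emph{Generic motives and motivic cohomology of fields}, arXiv:2408.06233.
\bibitem[dJ96]{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996).
\bibitem[Gar73]{Gar} H. Garland, \emph{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. \textbf{97} (1973).
\bibitem[Gei98]{Gei} T. Geisser, \emph{Tate's conjecture, algebraic cycles and rational $K$-theory in characteristic $p$}, $K$-Theory \textbf{13} (1998).
\bibitem[Gre23]{Gre} O. Gregory, \emph{Motivic cohomology and algebraic $K$-theory of some surfaces over finite fields}, arXiv:2302.09867.
\bibitem[Har77]{Har} G. Harder, \emph{Die Kohomologie $S$-arithmetischer Gruppen \"uber Funktionenk\"orpern}, Invent. Math. \textbf{42} (1977).
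\bibitem[IK99]{IK} A. Iarrobino and V. Kanev, \emph{Power sums, Gorenstein algebras, and determinantal loci}, Lecture Notes in Math. 1721, Springer, 1999.
\bibitem[Izh91]{Izh} O. Izhboldin, \emph{On $p$-torsion in $K_*^M$ for fields of characteristic $p$}, Adv. Soviet Math. \textbf{4} (1991).
\bibitem[Kah03]{Kahn} B. Kahn, \emph{\'Equivalences rationnelle et num\'erique sur certaines vari\'et\'es de type ab\'elien sur un corps fini}, Ann. Sci. \'Ecole Norm. Sup. \textbf{36} (2003).
\bibitem[LW54]{LW} S. Lang and A. Weil, \emph{Number of points of varieties in finite fields}, Amer. J. Math. \textbf{76} (1954).
\bibitem[Mil70]{Mil} J. Milnor, \emph{Algebraic $K$-theory and quadratic forms}, Invent. Math. \textbf{9} (1970).
\bibitem[Pre20]{Pre} \emph{Proof of the Parshin's conjecture}, preprint, arXiv:2011.05544.
\bibitem[Qui72]{Qui} D. Quillen, \emph{On the cohomology and $K$-theory of the general linear groups over a finite field}, Ann. of Math. \textbf{96} (1972).
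\bibitem[Sou84]{Sou} C. Soul\'e, \emph{Groupes de Chow et $K$-th\'eorie de vari\'et\'es sur un corps fini}, Math. Ann. \textbf{268} (1984).
\bibitem[Sun26]{Sun} Y. Sun, \emph{The Tate conjecture in positive characteristic}, preprint, arXiv:2611.28178.
\bibitem[Tao12]{Tao} T. Tao, \emph{Expanding polynomials over finite fields of large characteristic, and a regularity lemma for definable sets}, arXiv:1211.2894.
\bibitem[Voe11]{Voe} V. Voevodsky, \emph{On motivic cohomology with $\mathbf Z/l$-coefficients}, Ann. of Math. \textbf{174} (2011).
\end{thebibliography}

\end{document}
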